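# Analyticity of the surface tension for convex gradient interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the surface tension of the $\nabla\varphi$ interface model is real analytic, in every dimension $d\ge2$, when the potential is uniformly convex and is analytic in a strip with bounded second derivative. The potential need not be close to a quadratic. The result follows from a zero-free region for the partition function, which also gives analyticity in the temperature. Forward sensitivity analysis of a contracting Langevin system shows that the model is nearly Gaussian at a large scale, and a renormalization argument handles all larger scales. We also show that smoothness of the potential is not enough: for a generic small smooth perturbation of the quadratic potential, the surface tension is nowhere analytic.

## 1 Introduction

A gradient interface model is specified by potentials $V=(V_1,\dots,V_d)$, where $d\ge2$. For a height function $\varphi$ on the torus $\mathbb T=(\mathbb Z/N\mathbb Z)^d$ with $\varphi(0)=0$, put $\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$. The partition function and the free energy are
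$$
Z_N(V)=\int\exp\Big(-\sum_{x,i}V_i(\nabla_i\varphi(x))\Big)\prod_{x\ne0}\mathrm d\varphi(x),\qquad f(V)=-\lim_{N\to\infty}N^{-d}\log Z_N(V).
$$
For a single potential $V$, the surface tension at slope $p\in\mathbb R^d$ is
$$
\sigma(p)=f\big(V(p_1+\cdot),\dots,V(p_d+\cdot)\big)-f(V,\dots,V).
$$
We ask whether these functions are analytic when $V$ is uniformly convex. In other words, does convexity exclude phase transitions of every order?

Funaki and Spohn [14] showed that $\sigma$ is $C^{1,1}$ and governs the macroscopic motion of the interface. Armstrong and Wu [4] proved $\sigma\in C^{2,\beta}$ when $V''$ is Hölder continuous, and Armstrong and Dario [3] proved $\sigma\in C^2$ without that condition. These are the strongest published results we know for general uniformly convex potentials. The paper [4] records the conjecture that $\sigma$ is $C^\infty$ for regular $V$, and Sheffield's conjecture [19, Section 10.1.1] that no regularity of $V$ is needed. To our knowledge, analyticity has been obtained only for small perturbations of the Gaussian model, such as the dilute dipole gas [15, 10].

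Our starting point is the method of Flynn [12]. Given a contracting random recursion $x_{n+1}=F(x_n,\xi_{n+1},\theta)$, he adjoins the sensitivity
$$
m_{n+1}=\partial_xF(x_n,\xi_{n+1},\theta)\,m_n+\partial_\theta F(x_n,\xi_{n+1},\theta).
$$
Contraction in a weighted norm controls the pair, and derivatives of stationary expectations become averages of $m_n$. We apply this to the fluctuations of the interface below a length $L$. The parameter $\theta$ is the entire field above that length.

The results for the surface tension are as follows.

**Theorem 1.1.** *Let $d\ge2$.*

*(i) Suppose $V:\mathbb R\to\mathbb R$ has $\inf V''>0$ and extends holomorphically to a strip about $\mathbb R$ on which $V''$ is bounded. Then $\sigma$ extends holomorphically to a tube $\{p\in\mathbb C^d:|\operatorname{Im}p|<\delta\}$.*

*(ii) There are even $C^\infty$ potentials, with $V(t)-t^2/2$ arbitrarily small in any given $C^r$ norm, for which $\sigma$ is not real analytic near any point.*

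Part (ii) shows that Sheffield's conjecture cannot be strengthened from smoothness to analyticity. Both parts are deduced from Theorem 1.3 below.

### 1.1 Overview of main results

**1.1.1 Contraction framework.** In Section 2 we integrate out the fluctuations below scale $L$. The Hessian of the resulting energy is an average of a sensitivity process. Contraction in weighted $\ell^2$ norms shows that this Hessian is almost local. Contraction in an $\ell^p$ norm with $p>2$ shows that it is almost constant.

**1.1.2 Localization.** In Section 3 a change of measure turns approximate locality into an exact representation by terms of finite range.

**1.1.3 Contraction across scales.** In Section 4 we show that a small complex perturbation of a massless Gaussian field has a nonzero partition function. Section 5 checks that the representation of Section 3 is such a perturbation.

We now fix notation. Distances on $\mathbb T$ are taken in the maximum norm. An *edge field* is a map $\eta:\mathbb T\to\mathbb R^d$. Its $\ell^2$ norm is $|\eta|$, and $|\eta|_Y$ is the norm of its restriction to $Y$. For a tuple of potentials, $V(\eta)$ means $\sum_{x,i}V_i(\eta_i(x))$.

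A translation invariant operator is identified with its symbol, a function of $k\in(\mathbb R/2\pi\mathbb Z)^d$. It has *range* $l$ if its kernel vanishes at distances greater than $l$. We write $\nabla^n$ for lattice differences of order $n$ and $\partial^n$ for derivatives in $k$. Let $\omega=\nabla^*\nabla\asymp|k|^2$, and let $\Pi=\nabla\omega^{-1}\nabla^*$ be the projection onto gradients. We use three standard Green function estimates, all uniform in $N$:

- $|\Pi(x,y)|\le C(1+|x-y|)^{-d}$;
- $\Pi$ is bounded on $\ell^4$ (the discrete Calderón–Zygmund inequality);
- the Gaussian field with covariance $\omega^{-1}$ has $\operatorname{Var}(\varphi(x)-\varphi(0))\le C\log(2+|x|)$.

Constants $c,C>0$ may change from line to line. They never depend on $N$, and depend on a length scale only when a subscript says so. The word "const" denotes a quantity independent of the field, nonzero when it is a factor.

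**Assumption 1.2.** *For some $0<\lambda\le\Lambda$ and $\alpha\in(0,1]$, each $V_i$ is real and $C^2$, with $\lambda\le V_i''\le\Lambda$ and $|V_i''(s)-V_i''(t)|\le\Lambda|s-t|^\alpha$.*

**Theorem 1.3.** *There are $\delta>0$ and integers $L_0,\ell\ge2$, depending only on $d,\lambda,\Lambda,\alpha$, with the following property. Let $V$ satisfy Assumption 1.2, and let $W_i:\mathbb R\to\mathbb C$ be measurable with $|W_i(t)|\le\delta(1+t^2)$. Then*
$$Z_N(V+W)\ne0\qquad\text{for all }N=L_0\ell^{J+1},\ J\ge0 .$$

**Corollary 1.4.** *Let $V$ satisfy Assumption 1.2, and let the $W_i$ be real $C^2$ functions with bounded second derivatives. Then $s\mapsto f(V+sW)$ is real analytic near $0$. In particular, $\beta\mapsto f(\beta V)$ is real analytic on $(0,\infty)$.*

**1.1.4 Non-analytic potentials.** Theorem 1.1(ii) is proved in Section 6. The obstruction comes from long straight chains of edges. The sum of the gradients along a chain of length $n$ fluctuates very little, but its mean moves $n$ times as fast as the slope.

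## 2 Contraction framework

We need smoothing operators of finite range.

**Proposition 2.1.** *Let $A=\nabla^*\bar a\nabla$, where $\bar a$ is a real symmetric matrix with $C_*^{-1}\le\bar a\le C_*$. For large $l$ the following hold, with constants depending on $d$ and $C_*$.*

*(i) There is a polynomial $P_l$ in $A$, of range $l/(16d)$, such that*
$$P_l\asymp(1+l|k|)^{-2},\qquad1-P_l\asymp l^2|k|^2P_l,\qquad|\partial^nP_l|\le C_nl^nP_l .$$

*(ii) There is a linear map $\psi\mapsto\psi^{(l)}$ from symbols to symbols of range $l/4$. It commutes with $\partial$ and preserves reality and evenness. If $|\partial^n\psi|\le l^n(1+l|k|)^{-K}$ for one pair $n,K\ge0$, then $|\psi-\psi^{(l)}|\le C_{n,K}(1+l|k|)^{-K}$.*

*Proof.* This is deferred to the appendix. ∎

After rescaling $\varphi$ we may assume $\lambda=1$. Linear terms in $V_i$ sum to zero on the torus, so we may also assume $V_i(0)=V_i'(0)=0$. Put $U_i(t)=V_i(t)-t^2/2$, so that $0\le U_i''\le\Lambda$.

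Let $L$ be a large divisor of $N$. With $P=P_L$ constructed from $A=\omega$, define
$$S=\Pi(1-P^{3d}),\qquad M=P^d,\qquad F=P^d(2-P^{3d}).$$
The operators $S$ and $M$ have range $L$ and norm at most $1$. By Plancherel's identity, $M$ has norm at most $CL^{-d/2}$ from $\ell^2$ to $\ell^\infty$. The same computation bounds the $\ell^1$ norm of the kernel of $P^{3d}$ by $C$, so $S$ is bounded on $\ell^4$ uniformly in $L$. Also $0<F\le2$ and $F\asymp(1+L|k|)^{-2d}$.

Since $S^2+M^2F\Pi=\Pi$,
$$
Z_N(V+W)=\mathrm{const}\cdot\mathbb E\,\mathcal Z(\nabla\varphi),\qquad\mathcal Z(\eta)=\mathbb E\,e^{-(U+W)(M\eta+S\xi)}.\tag{2.1}
$$
Here $\xi$ is a standard Gaussian edge field, and $\varphi$ is Gaussian with covariance $F/\omega$ on the modes $k\ne0$. For $0\le t\le1$ define
$$G_t(y)=-\log\mathbb E\,e^{-U(y+\sqrt t\,S\xi)} .$$
This function is convex by Prékopa's theorem [7].

**Proposition 2.2.** *There is $p_0>2$ such that, uniformly in $t,y,y',L,N$:*

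*(i) $\|e^gG_t''(y)e^{-g}\|\le C$ for every $(c/L)$-Lipschitz function $g:\mathbb T\to\mathbb R$;*

*(ii) $\|G_t''(y)-G_t''(y')\|\le C\|y-y'\|_{\ell^{p_0}}^\alpha$.*

*Proof.* Write $S$ for $\sqrt t\,S$. With $B$ a standard Brownian motion, consider
$$\mathrm d\zeta_s=-\big(\zeta_s+SU'(y+S\zeta_s)\big)\,\mathrm ds+\sqrt2\,\mathrm dB_s,\qquad\zeta_0=0 .$$
Two solutions with the same noise approach each other at rate $e^{-s}$. The stationary mean of $U'(y+S\zeta)$ is $G_t'(y)$, so $\mathbb E\,U'(y+S\zeta_s)\to G_t'(y)$.

Let $a_s=U''(y+S\zeta_s)$, a diagonal matrix. The sensitivity $m_s=\partial\zeta_s/\partial y$ solves
$$\dot m_s=-(1+Sa_sS)m_s-Sa_s .$$
The propagator of this equation satisfies $\|\Phi(s,s')\|\le e^{-(s-s')}$, and
$$
\frac{\partial}{\partial y}\mathbb E\,U'(y+S\zeta_s)=\mathbb E\Big[a_s-a_s\int_0^sS\Phi(s,s')S\,a_{s'}\,\mathrm ds'\Big].\tag{2.2}
$$
We prove (i) and (ii) for the right side, uniformly in $s$. The second bound gives equicontinuity in $y$. Hence (2.2) converges to $G_t''(y)$ and both bounds pass to the limit.

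For (i), split $S$ into its pieces between neighbouring cubes of side $L$. This gives $\|e^gSe^{-g}-S\|\le CL\operatorname{Lip}(g)$ when $L\operatorname{Lip}(g)\le1$. For small $c$, conjugation therefore changes $Sa_sS$ by at most $1/2$ in norm. So $\|e^g\Phi(s,s')e^{-g}\|\le e^{-(s-s')/2}$, which proves (i).

For (ii), run the systems at $y$ and $y'$ with the same noise. Then
$$
(y+S\zeta_s)-(y'+S\zeta_s')=(y-y')-\int_0^sS\tilde\Phi(s,s')S\,\tilde a_{s'}(y-y')\,\mathrm ds',\tag{2.3}
$$
where $\tilde a_s$ is diagonal with entries in $[0,\Lambda]$ and $\tilde\Phi$ is the corresponding propagator. The matrix $T=S\tilde\Phi S$ has $\ell^2$ operator norm at most $e^{-(s-s')}$. It solves $\partial_sT=-(1+S^2\tilde a_s)T$, so its $\ell^4$ operator norm is at most $Ce^{C(s-s')}$. By the Riesz–Thorin theorem, its $\ell^{p_0}$ operator norm is at most $Ce^{-(s-s')/2}$ for some $p_0>2$.

Thus (2.3) is at most $C\|y-y'\|_{\ell^{p_0}}$ at every site. It follows that $\|a_s-a_s'\|\le C\|y-y'\|_{\ell^{p_0}}^\alpha$ for all $s$. Duhamel's formula for $\Phi$, inserted in (2.2), gives (ii). ∎

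**Corollary 2.3.** *The convex function $H(\eta)=G_1(M\eta)$ satisfies, with $\gamma=d(\frac12-\frac1{p_0})>0$,*
$$\|H''(\eta)\|\le C,\qquad\|[\chi,H''(\eta)]\|\le CL\operatorname{Lip}(\chi),\qquad\|H''(\eta)-H''(0)\|\le C(L^{-\gamma}|\eta|)^\alpha$$
*for every real function $\chi$ on $\mathbb T$. The entries of $H''$ and $G_t''$ between sites $x,x'$ are at most $Ce^{-c|x-x'|/L}$.*

*Proof.* Proposition 2.2(i) also holds for $H''=MG_1''M$, since $M$ has range $L$. Taking $g$ proportional to a distance function bounds the entries. Cauchy's estimate for $z\mapsto e^{z\chi}H''e^{-z\chi}$ bounds the commutator. The remaining claim follows from $\|M\eta\|_{\ell^{p_0}}\le CL^{-\gamma}|\eta|$. ∎

Formula (2.2) is the continuous-time form of the estimator in [12]. It is closely related to the Helffer–Sjöstrand representation used for this model in [17, 11], and to the linearized dynamics of [3]. The two changes of norm go back to Combes and Thomas and to Meyers, respectively.

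## 3 Localization

Let $R$ be a large multiple of $6$, and set
$$n_L=\lceil12d/(\gamma\alpha)\rceil,\qquad L=R^{n_L},\qquad\rho=RL,\qquad L_0=R^2L .$$
Powers of $L$ can then be absorbed in $e^{-cR}$ by decreasing $c$. We assume that $2L_0$ divides $N$.

We first define local energy densities. Choose $\chi\ge0$ supported in $\{|x|\le\rho\}$, with $\sum\chi^2=1$, $\chi\le C\rho^{-d/2}$ and $\operatorname{Lip}(\chi)\le C\rho^{-d/2-1}$. Let $\chi_x$ be its translate to $x$. Let $\eta^x$ equal $\eta$ within distance $2\rho$ of $x$, and zero elsewhere. Put
$$
g_x(\eta)=\int_0^1\langle\chi_x^2\eta,H'(s\eta^x)-H'(0)\rangle\,\mathrm ds,\qquad q_x(\eta)=\langle\chi_x^2\eta,H''(0)\eta^x\rangle,\qquad n_x(\eta)=\rho^{-d}|\eta^x|^2 .
$$

**Proposition 3.1.** *For every edge field,*
$$|q_x|\le Cn_x,\qquad\min(g_x,q_x)\ge-CR^{-1}n_x,\qquad|g_x-\tfrac12q_x|\le Cn_x(L^{-\gamma}|\eta^x|)^\alpha .$$

*Proof.* We have $g_x=\int_0^1(1-s)\langle\chi_x^2\eta^x,H''(s\eta^x)\eta^x\rangle\,\mathrm ds$. For any value $a\ge0$ of $H''$,
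$$\langle\chi_x^2\eta^x,a\eta^x\rangle=\langle\chi_x\eta^x,a\chi_x\eta^x\rangle+\langle\chi_x\eta^x,[\chi_x,a]\eta^x\rangle .$$
All three bounds now follow from Corollary 2.3. ∎

Partition $\mathbb T$ into blocks $B$ of side $L_0$. Let $B^+$ be the $L_0/4$-neighbourhood of $B$.

**Proposition 3.2.** *Suppose $|W_i(t)|\le e^{-R}(1+t^2)$. There are i.i.d. random elements attached to the sites, and complex random functions $r_B(\eta)$, such that*
$$\mathcal Z(\nabla\varphi)=\mathrm{const}\cdot e^{-\sum_xg_x(\nabla\varphi)}\;\mathbb E\,e^{-\sum_Br_B(\nabla\varphi)} .$$
*Each $r_B$ depends only on $\eta$ and the random elements in $B^+$. The family is covariant under block translations, and*
$$\mathbb E\exp\big(e^{cR}|r_B(\eta)|\big)\le C\exp\big(|\eta|_{B^+}^2\big).\tag{3.1}$$

*Proof.* Let $(\xi_t)_{0\le t\le1}$ be a standard Brownian motion in the space of edge fields. Write $z=(\eta,\xi)$, and put
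$$|z(x)|=|\eta(x)|+\sup_t|\xi_t(x)|,\qquad[z]_x=\sum_{x'}e^{-c|x-x'|/L}|z(x')| .$$
The constant $c$ in this definition will be decreased finitely many times.

*A local change of measure.* Let $u_t^\circ(y)=-SG_{1-t}'(y)$. The field $G_{1-t}'(0)$ is constant in space, so $u_t^\circ(0)=0$. Solve, path by path,
$$Y_t^*=M\eta+S\xi_t+S\int_0^tu_s^*\,\mathrm ds,\qquad u_t^*=u_t^\circ(Y_t^*).$$
Gronwall's inequality in the weighted norms of Proposition 2.2(i) gives
$$|u_t^*(x;z)-u_t^*(x;z')|\le C[z-z']_x.\tag{3.2}$$
Let $u_t(x)$ be the value of $u_t^*(x)$ when $z$ is set to zero at distance greater than $\rho$ from $x$. Define
$$Y_t=M\eta+S\xi_t+S\int_0^tu_s\,\mathrm ds,\qquad\mathcal A=U(Y_1)+\int_0^1\langle u_t,\mathrm d\xi_t\rangle+\frac12\int_0^1|u_t|^2\,\mathrm dt .$$
The process $u$ is adapted and grows at most linearly in $\xi$. Girsanov's theorem therefore applies and gives
$$\mathcal Z(\eta)=\mathbb E\,e^{-\mathcal A-W(Y_1)}.\tag{3.3}$$

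*The error.* The function $G_t$ solves $\partial_tG_t=\frac12\operatorname{tr}(S^2G_t'')-\frac12|SG_t'|^2$. Put $\Delta_t=u_t-u_t^\circ(Y_t)$. Itô's formula for $G_{1-t}(Y_t)$ gives
$$\mathcal A=H(\eta)+\int_0^1\langle\Delta_t,\mathrm d\xi_t\rangle+\frac12\int_0^1|\Delta_t|^2\,\mathrm dt .$$
Put also $\tilde\Delta=\sum_x\chi_x^2\int_0^1(H'(s\eta)-H'(s\eta^x))\,\mathrm ds$. Then
$$
\mathcal F:=\mathcal A-H(0)-\langle H'(0),\eta\rangle-\sum_xg_x=\int_0^1\langle\Delta_t,\mathrm d\xi_t\rangle+\frac12\int_0^1|\Delta_t|^2\,\mathrm dt+\langle\eta,\tilde\Delta\rangle.\tag{3.4}
$$
The first expression shows that $\mathcal F$ is a sum over sites $x$ of terms that depend only on $z$ within distance $2\rho$ of $x$. We use the second expression to estimate it.

By (3.2), $|u_t(x)-u_t^*(x)|\le e^{-cR}[z]_x$. Moreover $\Delta=u-u^*+u^\circ(Y^*)-u^\circ(Y)$ and $Y-Y^*=S\int(u-u^*)$. The decay of the entries of $G_t''$ therefore gives
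$$|\Delta_t(x;z)|\le e^{-cR}[z]_x,\qquad|\Delta_t(x;z)-\Delta_t(x;z')|\le L^C[z-z']_x.\tag{3.5}$$
The decay of the entries of $H''$ gives the same bounds for $\tilde\Delta$.

*Splitting the error.* Partition $\mathbb T$ into cubes $b$ of side $\rho$. Colour them by their position modulo $6$, and order them colour by colour. Let $E_b$ be the operator that sets $\eta=0$ on $b$ and averages over $\xi$ on $b$. These operators commute, and telescoping gives
$$\mathcal F=\mathrm{const}+\sum_br_b,\qquad r_b=\Big(\prod_{b'<b}E_{b'}\Big)(1-E_b)\mathcal F .$$
We take versions that are jointly measurable in $(\eta,\xi)$. The function $(1-E_b)\mathcal F$ depends only on $z$ in the $4\rho$-neighbourhood $b^*$ of $b$, which meets no other cube of the same colour. So $r_b$ depends only on $z$ in $b^*$, and the family is covariant under block translations.

To bound $r_b$, we may set $\eta=0$ outside $b^*$ and on the earlier cubes. Obtain $z'$ from $z$ by setting $\eta=0$ on $b$ and resampling $\xi$ on $b$. Then $r_b$ is a conditional expectation of $\mathcal F(z)-\mathcal F(z')$.

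Take the geometric mean of the two bounds in (3.5). It shows that on passing from $z$ to $z'$, both $\Delta_t(x)$ and $\tilde\Delta(x)$ change by at most
$$e^{-cR}e^{-c\operatorname{dist}(x,b)/L}\big([z]_x+[z']_x\big).$$
For $x\in b$ this also bounds the fields themselves. By (3.4), $\mathcal F(z)-\mathcal F(z')=\mathcal M+\mathcal R$, where $\mathcal M$ is a stochastic integral and
$$\langle\mathcal M\rangle+|\mathcal R|\le e^{-cR}\,\Xi,\qquad\Xi=\sum_xe^{-c\operatorname{dist}(x,b)/L}\big(|z(x)|^2+|z'(x)|^2\big).$$
Independence of the sites gives $\mathbb Ee^{s\Xi}\le Ce^{|\eta|^2}$ for $0\le s\le\rho^{-d}$. Also $\mathbb Ee^{s|\mathcal M|}\le2(\mathbb Ee^{2s^2\langle\mathcal M\rangle})^{1/2}$ for every $s\ge0$. The Cauchy–Schwarz and Jensen inequalities now give (3.1) for $r_b$, with a smaller $c$.

Finally, set $r_B=\sum_{b\subset B}r_b+\sum_{x\in B,i}W_i(Y_{1,i}(x))$. The second sum is at most $e^{-R}L^C(1+\sum_{x\in B^+}|z(x)|^2)$ in modulus. Hölder's inequality over these $R^d+1$ terms proves (3.1). The representation follows from (3.3), because $H'(0)$ is constant in space and hence orthogonal to gradients. ∎

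The drift $u^*$ is Föllmer's [13], and is the optimizer in the formula of Boué and Dupuis [6]. Its truncation serves the same purpose as the block expansions of Olivieri and Picco [18].

## 4 Contraction across scales

This section is independent of the potential. Its scheme is the renormalization group of Brydges and Yau [10], in the finite range form of [9, 2]. The weights adapt an idea from [1], and the real covariances follow the polynomial method of [5]. We give a full proof because we need complex covariances together with weights that are only just integrable.

Fix $\theta\in(0,1)$ and $A=\nabla^*\bar a\nabla$ as in Proposition 2.1. Constants in this section depend only on $d,C_*,\theta$, unless they carry a subscript. We choose a large even $\ell$, then a large $\Theta$, and then a small $\varepsilon_0$. Put
$$L_j=\ell^jL_0,\qquad N=L_{J+1},\qquad P_j=P_{L_j},\qquad\varepsilon_j=2^{-j}\varepsilon_0 .$$

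A *$j$-polymer* $X$ is a union of blocks of side $L_j$. It has $|X|$ blocks, and $X^+$ is its $L_j/4$-neighbourhood. Blocks *touch* if their distance is at most $1$, and connectedness refers to this relation. A connected polymer is *small* if $|X|\le2^{d+2}$.

An *activity* at scale $j$ is a family of complex $C^3$ functions $K(X,\varphi)$ such that:

- $K(X)$ depends only on $\nabla\varphi$ in $X^+$, and $K(\emptyset)=1$;
- $K(X\cup Y)=K(X)K(Y)$ when $X$ and $Y$ do not touch;
- $K$ is covariant under translations in $L_j\mathbb Z^d$.

For a height function $v$ and a function $\mathcal G$ of $\varphi$, define
$$|v|_j=\max_{1\le n\le d+1}L_j^{d/2-1+n}\|\nabla^nv\|_\infty,\qquad\|\mathcal G\|_{j,\varphi}=\sum_{n=0}^3\frac1{n!}\sup_{|v_i|_j\le1}|D^n\mathcal G(\varphi)[v_1,\dots,v_n]| .$$
The second quantity is submultiplicative. It is nonincreasing in $j$, since $|v|_j\le\ell^{-d/2}|v|_{j+1}$. We write $|v|_{j,B}$ when the supremum in $|v|_j$ is restricted to sites within $L_j/8$ of $B$.

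For a positive definite operator $\Gamma$ and a set $Y$ of sites, let
$$\|\eta\|_{\Gamma,Y}^2=\min\{\langle\eta',\Gamma^{-1}\eta'\rangle:\eta'=\eta\text{ on }Y\}=\langle\eta|_Y,(\Gamma_Y)^{-1}\eta|_Y\rangle,$$
where $\Gamma_Y$ is the submatrix indexed by $Y$. Our weights are
$$\mathcal W_j(X,\varphi)=\tfrac12\|\nabla\varphi\|^2_{\Gamma_j,X^+},\qquad\Gamma_j=\Big(1+\theta+\frac\theta{j+1}\Big)\big(P_j^{3d}+\theta P_j^{2d}\big)\bar a^{-1},$$
and the norm of an activity is
$$\|K\|_j=\sup_{X\ne\emptyset\text{ connected}}\ \sup_\varphi\ \Theta^{|X|}e^{-\mathcal W_j(X,\varphi)}\|K(X)\|_{j,\varphi}.$$

**Theorem 4.1.** *The parameters $\ell,\Theta,\varepsilon_0$ can be chosen so that the following holds for all large $L_0$ and all $J\ge0$. Let $e$ be a real even symbol with*
$$|\partial^ne|\le\varepsilon_0|k|^{-n}(1+L_0|k|)^{n-12d}\qquad(k\neq0,\ 0\le n\le12d).\tag{4.1}$$
*Let $\varphi$ be Gaussian with covariance $\mathcal C=(P_0^{3d}+e)/A$ on $k\ne0$. If $\|K\|_0\le\varepsilon_0$, then $\mathbb E\sum_XK(X,\varphi)\ne0$.*

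The proof rests on four propositions. For a complex symmetric $d\times d$ matrix $t$, write
$$t(X,\varphi)=\tfrac12\sum_{x\in X}\nabla\varphi(x)\cdot t\nabla\varphi(x),\qquad\mathcal C^t=(\mathcal C^{-1}+\nabla^*t\nabla)^{-1}.$$
The real reference covariances are $\mathcal C^*_{j+1}=(P_j^{3d}-P_{j+1}^{3d})/A$ for $j<J$, and $\mathcal C^*_{J+1}=P_J^{3d}/A$. At the last scale we consider only the frequencies of the torus. There the zero mode, which does not affect gradients, is given variance $L_J^2$.

**Proposition 4.2.** *For $|t|\le\varepsilon_0$ one can write $\mathcal C^t=\mathcal C_1+\dots+\mathcal C_{J+1}$ on $k\ne0$. The symbols $\mathcal C_j$ are even and continuous in $t$, and have range $L_j/4$ for $j\le J$. For $0\le j\le J$,*
$$\mathcal C^*_{j+1}\ge cL_j^2P_j^{3d+1},\qquad|\mathcal C_{j+1}-\mathcal C^*_{j+1}|\le C_\ell\,\varepsilon_0L_j^2P_j^{6d}.\tag{4.2}$$

*Proof.* Write $P_j-P_{j+1}=P_j(1-P_{j+1})-P_{j+1}(1-P_j)$. The second term is at most $C\ell^{-2}$ times the first. Hence $P_j-P_{j+1}\ge\frac12P_j(1-P_{j+1})\ge0$, which gives the first bound.

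With $b=\nabla^*t\nabla/A$ we have $\mathcal C^t=(P_0^{3d}+e^t)/A$, where
$$e^t=e-\frac{b\,(P_0^{3d}+e)^2}{1+b\,(P_0^{3d}+e)} .$$
Since $|\partial^nb|\le C_n|t||k|^{-n}$, the symbol $e^t$ satisfies (4.1) with $C\varepsilon_0$ in place of $\varepsilon_0$.

Fix a smooth even function $\kappa$ that vanishes for $|k|\le1$ and equals $1$ for $|k|\ge2$. Let $\psi_0=0$, and $\psi_j=\kappa(L_jk)e^t/A$ for $j\ge1$. Then $\partial^{12d}\psi_j$ vanishes for $|k|<1/L_j$ and is at most $C\varepsilon_0|k|^{-2-12d}$ elsewhere. By Proposition 2.1(ii), the truncation $\psi_j^\circ=\psi_j^{(L_j)}$ satisfies $|\psi_j-\psi_j^\circ|\le C\varepsilon_0L_j^2P_j^{6d}$. Directly, $|\psi_{j+1}-\psi_j|\le C_\ell\varepsilon_0L_j^2P_j^{6d}$.

Set $\mathcal C_{j+1}=\mathcal C_{j+1}^*+\psi_{j+1}^\circ-\psi_j^\circ$ for $j<J$. For $k\ne0$ set $\mathcal C_{J+1}=\mathcal C^*_{J+1}+\psi_{J+1}-\psi_J^\circ$. The sum is $\mathcal C^t$, because $\kappa(Nk)=1$ at every nonzero frequency of the torus. ∎

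**Proposition 4.3.** *Let $\mathfrak q$ be a quadratic form depending only on $\eta|_Y$, with $0\le\mathfrak q(\eta)\le\langle\eta,\Gamma^{-1}\eta\rangle$. Let $\zeta$ be a centred real Gaussian field with covariance $\Sigma$. If $\Sigma\le(1-c)\Gamma$ and $\Sigma+\Gamma'\le\Gamma$, with $\Gamma'$ positive definite, then*
$$\mathbb E\,e^{\mathfrak q(\eta+\zeta)/2}\le\exp\Big(\frac{\mathbb E\,\mathfrak q(\zeta)}{2c}+\frac12\|\eta\|^2_{\Gamma',Y}\Big).$$

*Proof.* The left side equals
$$\det(1-\Sigma^{1/2}\mathfrak q\Sigma^{1/2})^{-1/2}\exp\tfrac12\sup_u\big[\mathfrak q(\eta+\Sigma^{1/2}u)-|u|^2\big].$$
The eigenvalues of $\Sigma^{1/2}\mathfrak q\Sigma^{1/2}$ lie in $[0,1-c]$ and sum to $\mathbb E\,\mathfrak q(\zeta)$, which bounds the determinant. In the supremum, $\eta$ may be replaced by any $\eta'$ that agrees with it on $Y$. Since $\Gamma^{-1}\le(\Sigma+\Gamma')^{-1}$, we have $\mathfrak q(\eta'+\Sigma^{1/2}u)\le\langle\eta',\Gamma'^{-1}\eta'\rangle+|u|^2$. ∎

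A complex symmetric matrix $\mathcal C'+i\mathcal C''$ with $\mathcal C'>0$ defines a complex Gaussian measure of total mass one on real fields. Its Fourier transform shows that the usual rules for marginals, convolution and independence hold. Let $T=\mathcal C'^{-1/2}\mathcal C''\mathcal C'^{-1/2}$. Diagonalizing $T$ shows that the total variation measure is
$$\det(1+T^2)^{1/4}\;\mathcal N\big(0,\ \mathcal C'^{1/2}(1+T^2)\mathcal C'^{1/2}\big).\tag{4.3}$$
For a $j$-polymer $X$, take the marginal of the measure with covariance $\mathcal C_{j+1}$ on the sites that determine $\nabla\zeta$ in $X^+$. Let $\mu_X$ be its total variation measure.

**Proposition 4.4.** *With $\varsigma_j=c(j+2)^{-2}$, the following hold.*

*(i) $\mathcal W_j(X,\varphi)$ is increasing in $X$ and additive over polymers that do not touch. Also $\sum_{B\subset X}|\varphi|_{j,B}^2\le C\mathcal W_j(X,\varphi)$.*

*(ii) If $j<J$ and $X'$ is a $(j+1)$-polymer with $X^+\subset X'^+$, then*
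$$\int e^{(1+\varsigma_j)\mathcal W_j(X,\varphi+\zeta)}\,\mathrm d\mu_X(\zeta)\le C^{|X|}e^{(1-\varsigma_j)\mathcal W_{j+1}(X',\varphi)} .$$

*(iii) If in addition $X$ is small, then $\int e^{\mathcal W_j(X,\varphi+\zeta)}\,\mathrm d\mu_X(\zeta)\le Ce^{\mathcal W_{j+1}(X',\varphi)/2}$.*

*(iv) For all $j\le J$ and all $X$, $\int e^{\mathcal W_j(X,\zeta)}\,\mathrm d\mu_X(\zeta)\le C^{|X|}$.*

*Proof.* Monotonicity is clear from the definition as a minimum. Additivity holds because $\Gamma_j$ has range $L_j/4$. Moreover,
$$\langle\eta,\Gamma_j^{-1}\eta\rangle\asymp\sum_{n=0}^{2d}L_j^{2n}|\nabla^n\eta|^2.\tag{4.4}$$
The lattice Sobolev inequality, applied around each block to the minimizing extension of $\nabla\varphi$, completes (i).

We next record a trace bound. Let $Y$ lie within $L_j/2$ of $X$, and let $\Gamma,\Sigma$ be symbols. Then
$$\Gamma\ge(1+L_j|k|)^{-2n},\quad0\le\Sigma\le(1+L_j|k|)^{-2n-2d}\quad\Longrightarrow\quad\operatorname{tr}(\Gamma_Y^{-1}\Sigma_Y)\le C_n|X|.\tag{4.5}$$
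Indeed, the trace is $\mathbb E\|\zeta\|_{\Gamma,Y}^2$ for $\zeta$ with covariance $\Sigma$. Extend $\zeta|_Y$ by multiplying $\zeta$ by a cutoff that is smooth at scale $L_j$. Then use $\mathbb E|\nabla^i\zeta(x)|^2\le C_nL_j^{-d-2i}$ for $i\le n$.

Apply (4.3) to $\mu_X$. By (4.2), $\|T\|\le C_\ell\varepsilon_0$. By (4.2) and (4.5), $\operatorname{tr}|T|\le C_\ell\varepsilon_0|X|$. For small $\varepsilon_0$, the measure $\mu_X$ therefore has mass at most $2^{|X|}$ and normalized covariance at most $(1+\theta/2)\mathcal C^*_{j+1}$. Our integrands are convex, so we may enlarge the covariance to this bound.

Since $\nabla A^{-1}\nabla^*\le\bar a^{-1}$, the covariance of $\nabla\zeta$ then satisfies
$$\Sigma\le(1+\theta/2)(P_j^{3d}-P_{j+1}^{3d})\,\bar a^{-1},$$
where the term $P_{j+1}^{3d}$ is absent if $j=J$. For (ii), use Proposition 4.3 with $\Gamma=\Gamma_j/(1+\varsigma_j)$ and $\Gamma'=\Gamma_{j+1}/(1-\varsigma_j)$. Its hypotheses hold because the scalar prefactor in $\Gamma_j$ exceeds $1+\theta$ and drops by $\theta/((j+1)(j+2))$ at each step. The trace term is bounded by (4.5).

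For (iii) and (iv), use instead $\Gamma=\Gamma_j$ and $\Gamma'=\theta P_j^{2d}\bar a^{-1}$. Taking $\varphi=0$ gives (iv). For (iii), let $\eta'$ be the minimizing extension in $\mathcal W=\mathcal W_{j+1}(X',\varphi)$. Cut it off at scale $L_j$ around the small set $X$. By (4.4) and the Sobolev inequality,
$$\|\nabla\varphi\|_{\Gamma',X^+}^2\le CL_j^d\|\eta'\|_\infty^2+C\sum_{n=1}^{2d}L_j^{2n}|\nabla^n\eta'|^2\le C\ell^{-2}\mathcal W .$$
This proves (iii) for large $\ell$. ∎

Write $E$ for convolution with the Gaussian measure of covariance $\mathcal C_{j+1}$.

**Proposition 4.5.** *Let $j<J$, $|t|\le\varepsilon_j$ and $\|K\|_j\le\varepsilon_j$. There are a symmetric matrix $\beta$ with $|\beta|\le\varepsilon_j/2$, and an activity $K'$ with $\|K'\|_{j+1}\le\varepsilon_j/2$, such that*
$$E\Big[e^{t(\mathbb T)}\sum_XK(X)\Big]=\mathrm{const}\cdot e^{(t+\beta)(\mathbb T)}\sum_{X'}K'(X').\tag{4.6}$$

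*Proof.* Write $\varepsilon=\varepsilon_j$.

*Reblocking.* In each small $X$ choose a block $b(X)$, covariantly under translations. Let $\pi(X)$ be the $(j+1)$-block containing $b(X)$. For any other connected $X$, let $\pi(X)$ be the smallest $(j+1)$-polymer containing $X$. In that case, cutting a walk around a spanning tree into pieces of $\ell$ blocks gives
$$|\pi(X)|\le2^d(1+2|X|/\ell)\le|X|/2.\tag{4.7}$$
For general $X$, take the union over components. For large $\ell$ we always have $X^+\subset\pi(X)^+$.

*The local part.* Let $X$ be small and $\mathcal G=EK(X)$. Let $\mathrm{Av}$ be the average over translations by $\{0,\dots,L_j-1\}^d$. Let $l_x$ be an affine function near $X$ with gradient $\nabla\varphi(x)$. Define
$$\operatorname{Loc}\mathcal G(\varphi)=\mathcal G(0)+D\mathcal G(0)\big[\varphi-(1-\mathrm{Av})^{d+1}\varphi\big]+\frac1{2L_j^d}\sum_{x\in b(X)}D^2\mathcal G(0)[l_x,l_x].$$
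Here and below, a function given near $X$ is extended to $\mathbb T$ by subtracting a constant and multiplying by a cutoff at scale $L_j$. This preserves its gradient on $X^+$ and costs a factor $C$ in $|\cdot|_j$.

For a $(j+1)$-block $B'$ put
$$h(B')=E\,t(B')+\sum_{X\text{ small},\ \pi(X)=B'}\operatorname{Loc}EK(X).$$
The linear terms cancel in the sum over all $B'$. Indeed, $\varphi-(1-\mathrm{Av})^{d+1}\varphi$ lies in the image of $\mathrm{Av}$, so the sum of its translates by $L_j\mathbb Z^d$ is constant. By covariance,
$$\sum_{B'}h(B')=\mathrm{const}+(t+\beta)(\mathbb T)$$
for a symmetric matrix $\beta$. Proposition 4.4(iv) gives $|\beta|\le C\varepsilon/\Theta\le\varepsilon/2$.

*The new activity.* Define
$$K'(X')=\sum_{X,Y,Y'}E\Big[K(X)\prod_{B\subset Y}(e^{t(B)}-1)\Big]\prod_{B'\subset Y'}(e^{-h(B')}-1).\tag{4.8}$$
The sum is over $j$-polymers $X,Y$ and $(j+1)$-polymers $Y'$ with $\pi(X)\cup\bar Y\cup Y'=X'$, where $\bar Y$ is the smallest $(j+1)$-polymer containing $Y$. Summing over $X'$ gives (4.6). Locality and covariance are immediate. Factorization holds because $\mathcal C_{j+1}$ has range $L_{j+1}/4$.

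*Terms of higher order.* Call the components of $X$, the blocks of $Y$ and the blocks of $Y'$ the *objects* of a term in (4.8). We have
$$\|t(B)\|_{j,\varphi}\le C\varepsilon(1+|\varphi|_{j,B}^2),\qquad\|h(B')\|_{j+1,\varphi}\le C_\ell\varepsilon(1+|\varphi|_{j+1,B'}^2).$$
Use $e^x-1\le se^{x/s}$ with $s=\varepsilon^{9/10}$. If $\varepsilon_0$ is small, then $C_\ell\varepsilon_j^{1/10}\le\varsigma_j$ for every $j$. By Proposition 4.4(i) and (ii), applied to $X\cup Y$, each term of (4.8) has norm at most $e^{\mathcal W_{j+1}(X',\varphi)}$ times a product of one factor per object. The factor is $\varepsilon(C/\Theta)^{|X_i|}$ for a component $X_i$, and $C\varepsilon^{9/10}$ for a block.

Suppose an object is mapped to $n$ blocks of $X'$. For small $\varepsilon_0$, (4.7) shows that its factor is at most $\varepsilon^{3/4}(C/\Theta)^{2n}$. For a component that is not small, it is at most $\varepsilon(C/\Theta)^{2n}$. There are at most $8^{(3\ell)^d|X'|}$ terms. Choose $\Theta$ so that $8^{(3\ell)^d}(C/\Theta)^2\le1/(4\Theta)$.

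The terms with at least two objects then contribute at most $\varepsilon^{3/2}$ to $\|K'\|_{j+1}$. The terms whose only object is a component that is not small contribute at most $\varepsilon/4$.

*Terms of first order.* The remaining terms occur only when $X'$ is a single block $B'$. Their sum is
$$\sum_{X\text{ small},\ \pi(X)=B'}(1-\operatorname{Loc})EK(X)+\sum_{B\subset B'}E\big(e^{t(B)}-1-t(B)\big)+\big(e^{-h(B')}-1+h(B')\big).$$
Since $e^x-1-x\le s^2e^{x/s}$, the last two parts contribute at most $C_\ell\Theta\varepsilon^{9/5}$.

For the first part, put $\mathcal G=EK(X)$ and $\mathcal W=\mathcal W_{j+1}(B',\varphi)$. Proposition 4.4(iii) gives
$$\sup_{0\le s\le1}\|\mathcal G\|_{j,s\varphi}\le C\varepsilon\Theta^{-1}e^{\mathcal W/2}.$$
The difference $\mathcal G-\operatorname{Loc}\mathcal G$ is a sum of three pieces. Each gains a power of $\ell$ when $\varphi$ and the directions of differentiation are measured at scale $j+1$.

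- The Taylor remainder of order three gains $\ell^{-3d/2}$.
- The piece $D\mathcal G(0)[(1-\mathrm{Av})^{d+1}\varphi]$ also gains $\ell^{-3d/2}$, because $|(1-\mathrm{Av})^{d+1}v|_j\le CL_j^{3d/2}\|\nabla^{d+1}v\|_\infty$.
- The average of $\frac12D^2\mathcal G(0)[\varphi-l_x,\varphi+l_x]$ gains $\ell^{-d/2-1}\ell^{-d/2}$, because $\varphi-l_x$ is controlled near $X$ by differences of $\varphi$ of order at least two.

As $d\ge2$, each gain is at most $\ell^{-d-1}$. With Proposition 4.4(i) we obtain
$$\|(1-\operatorname{Loc})\mathcal G\|_{j+1,\varphi}\le C\ell^{-d-1}\varepsilon\Theta^{-1}(1+|\varphi|_{j+1,B'})^3e^{\mathcal W/2}\le C\ell^{-d-1}\varepsilon\Theta^{-1}e^{\mathcal W}.$$
There are at most $C\ell^d$ such sets $X$. Altogether,
$$\|K'\|_{j+1}\le C\varepsilon/\ell+\varepsilon/4+\varepsilon^{3/2}+C_\ell\Theta\varepsilon^{9/5}\le\varepsilon/2 .\qquad∎$$

*Proof of Theorem 4.1.* Consider sequences $(t_0,\dots,t_J)$ of complex symmetric matrices with $|t_j|\le\varepsilon_j$. Given such a sequence, decompose $\mathcal C^{t_0}$ by Proposition 4.2. Start from $K_0=K$. For $j<J$, let $(\beta_j,K_{j+1})$ be the output of Proposition 4.5 applied to $(t_j,K_j)$.

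The map
$$(t_j)_j\longmapsto\Big(-\sum_{i=j}^{J-1}\beta_i\Big)_j$$
preserves this compact convex set of sequences. It is continuous by dominated convergence, since it involves finitely many finite-dimensional Gaussian integrals and Proposition 4.4(ii) leaves a margin of integrability. Brouwer's theorem gives a fixed point. At that point $t_{j+1}=t_j+\beta_j$ and $t_J=0$.

Up to a nonzero factor, the expectation in the theorem is the integral of $e^{t_0(\mathbb T)}\sum_XK_0(X)$ with covariance $\mathcal C^{t_0}$. Integrate $\mathcal C_1,\dots,\mathcal C_J$ in turn using (4.6). The iterated integrals converge absolutely by Proposition 4.4. What remains is a nonzero multiple of the integral of $\sum_XK_J(X)$ with covariance $\mathcal C_{J+1}$. The torus has $\ell^d$ blocks at scale $J$, so Proposition 4.4(iv) shows that this integral differs from $1$ by at most $C_\ell\varepsilon_0<1$. ∎

## 5 Analyticity

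We now combine Sections 3 and 4. The symbols $F,q_x,g_x,r_B$ and the scales are those of Sections 2 and 3.

*Proof of Theorem 1.3.* Take $\delta=e^{-R}$, where $R$ is chosen last.

*The Gaussian part.* Write $\sum_xq_x(\eta)=\langle\eta,a\eta\rangle$, with $a$ symmetric and translation invariant of range $4\rho$. The bounds of Proposition 3.1 are local, so they also hold on $\mathbb Z^d$. Hence $-C/R\le a(k)\le C$ for all $k$. Bernstein's inequality gives $|\partial^na|\le C_n\rho^n$.

Put $\bar a=1+a(0)$, so that $C_*^{-1}\le\bar a\le C_*$ with $C_*$ independent of $R$ and $N$. We use Section 4 with this $\bar a$ and with $\theta=1/(8C_*)$. This fixes $\ell,\Theta,\varepsilon_0$.

Let $v_B=\sum_{x\in B}(\frac12q_x-g_x)$. By (2.1) and Proposition 3.2,
$$Z_N(V+W)=\mathrm{const}\cdot\mathbb E\sum_X\tilde K(X,\nabla\varphi),\qquad\tilde K(X,\eta)=\mathbb E\prod_{B\subset X}\big(e^{v_B(\eta)-r_B(\eta)}-1\big),$$
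where now $\varphi$ has covariance $\tilde{\mathcal C}=(\omega/F+\nabla^*a\nabla)^{-1}$. The family $\tilde K$ has all the properties of an activity at scale $0$, except possibly smoothness.

*A bound on $\tilde K$.* Put $\epsilon=R^{-2d}$ and $\nu_B=|\eta|_{B^+}^2$. By Proposition 3.1, the quadratic form $Q_B=\sum_{x\in B}(q_x+CR^{-1}n_x)$ is nonnegative, and $v_B\le Q_B/2$. If $\nu_B\le\epsilon^{-3}$, the same proposition and the choice of $n_L$ give $|v_B|\le CR^{9d}L^{-\gamma\alpha}\le\epsilon$. Thus in all cases
$$|e^{v_B}-1|\le2\epsilon+\exp\big(-\epsilon^{-2}+\epsilon\nu_B+Q_B/2\big).$$
By (3.1) and Jensen's inequality, the $L^{2^d}$ norms of $e^{|r_B|}$ and $e^{|r_B|}-1$ are at most $2e^{\epsilon\nu_B}$ and $2\epsilon e^{\epsilon\nu_B}$, respectively. The $r_B$ are independent within each of the $2^d$ parity classes of blocks. Hölder's inequality gives
$$|\tilde K(X,\eta)|\le\prod_{B\subset X}e^{2\epsilon\nu_B}\big(6\epsilon+2e^{-\epsilon^{-2}}e^{Q_B/2}\big).\tag{5.1}$$

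*Splitting the covariance.* Let $s=A\tilde{\mathcal C}$. Then $s\asymp F$, and
$$s-1=\frac{(F-1)\omega+F\,\nabla^*(a(0)-a)\nabla}{\omega+F\,\nabla^*a\nabla},\qquad|\partial^n(s-1)|\le C_n\,\rho|k|\,(|k|^{-1}+\rho)^n .$$
With $\kappa$ as in Proposition 4.2, put $\psi=\kappa(L_0k)(s-1)/A$ and $\psi^\circ=\psi^{(L_0)}$. Then
$$\tilde{\mathcal C}=\mathcal C_0+\frac{P_0^{3d}+e}A,\qquad\mathcal C_0=\frac{1-P_0^{3d}}A+\psi^\circ,\qquad e=(1-\kappa(L_0k))(s-1)+A(\psi-\psi^\circ),$$
and $\mathcal C_0$ has range $L_0/4$.

On the support of $\psi$ we have $|\partial^n\psi|\le C_nR^{-1}L_0^2(|k|^{-1}+\rho)^n$. Because $L_0=R^{n_L+2}$, we also have there
$$|k|^{-1}+\rho\le CL_0(1+L_0|k|)^{-1/(n_L+2)}.$$
Apply Proposition 2.1(ii) with sufficiently many derivatives. It yields, for every $n$,
$$|\partial^n(\psi-\psi^\circ)|\le C_nR^{-1}L_0^{2+n}(1+L_0|k|)^{-12d-2}.$$
So $e$ satisfies (4.1) when $R$ is large. In particular $\mathcal C_0\le\tilde{\mathcal C}$.

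Let $K_1$ be a large constant, fixed before $R$. For $|k|\le K_1/L_0$ we have $|\psi^\circ|\le CL_0^2/R$. For $|k|\ge K_1/L_0$ we have $\mathcal C_0\ge\tilde{\mathcal C}/2$, since $s\asymp F$. Together these give
$$\mathcal C_0\ge cL_0^2(1+L_0|k|)^{-2d-2}.\tag{5.2}$$

Let $\zeta$ have covariance $\mathcal C_0$, let $\Sigma$ be the covariance of $\nabla\zeta$, and let $\Gamma=(a+\frac18)^{-1}$. We claim that
$$\Sigma\le(1-c)\Gamma,\qquad\Sigma+\Gamma_0\le\Gamma,\qquad\mathbb E|\nabla\zeta(x)|^2\le CL^{-d}.\tag{5.3}$$
The first bound holds because $F\le2$ implies $\Sigma\le(a+\frac12)^{-1}$. The third holds because $\Sigma\le CF$. For $|k|\ge K_1/L_0$ the second follows from the first, as $\Gamma_0\le CK_1^{-2}$. For $|k|\le K_1/L_0$ we have $a(k)=a(0)+O(1/R)$ and $A\mathcal C_0=1-P_0^{3d}+O(1/R)$, so
$$\Sigma+\Gamma_0\le(1+6\theta)\bar a^{-1}\le(\bar a-\tfrac34)^{-1}\le\Gamma .$$

*The initial activity.* Define $K(X,\varphi)=\mathbb E\tilde K(X,\nabla\varphi+\nabla\zeta)$. It remains to show that $\|K\|_0\le\varepsilon_0$.

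Let $X$ be connected and $|v|_0\le1$. Subtract a constant from $v$ and cut it off at scale $L_0$ around $X$. This gives $\tilde v$ with the same gradient on $X^+$, and (5.2) shows that $\langle\tilde v,\mathcal C_0^{-1}\tilde v\rangle\le C|X|^3$. Move the derivatives onto the Gaussian density and apply Hölder's inequality. For any fixed $q>1$,
$$\|K(X)\|_{0,\varphi}\le C_q|X|^5\big(\mathbb E|\tilde K(X,\nabla\varphi+\nabla\zeta)|^q\big)^{1/q}.$$

Expand (5.1) according to the set $Y\subset X$ of blocks that take the second summand. The resulting quadratic forms are
$$\mathfrak q_Y=q\sum_{B\subset Y}Q_B+4q\epsilon\sum_{B\subset X}\nu_B .$$
For $q$ close to $1$ and $R$ large, $\mathfrak q_Y\le a+\frac18$. By (5.3), $\mathbb E\,\mathfrak q_Y(\nabla\zeta)\le C(|Y|/\epsilon+|X|)$. Proposition 4.3 with $\Gamma'=\Gamma_0$, summed over $Y$, gives
$$\|K(X)\|_{0,\varphi}\le C|X|^5\big(C\epsilon+Ce^{-\epsilon^{-2}+C\epsilon^{-1}}\big)^{|X|}e^{\mathcal W_0(X,\varphi)} .$$
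Hence $\|K\|_0\le\varepsilon_0$ for large $R$, and Theorem 4.1 applies. ∎

To pass to infinite volume we use the following. Write $f_N=-N^{-d}\log Z_N$.

**Proposition 5.1.** *If $\lambda\le V_i''\le\Lambda$, then $f(V)$ exists, and $|f_N(V)-f(V)|\le CN^{-1}\log N$ with $C=C(d,\lambda,\Lambda)$. Zero boundary conditions give the same limit.*

*Proof.* This is deferred to the appendix. ∎

*Proof of Corollary 1.4 and Theorem 1.1(i).* Let $W^z$ depend holomorphically on $z$ in a complex ball about $0$. Suppose $W^0=0$ and $|W_i^z(t)|\le\min(\delta,\lambda/4)(1+t^2)$. Along the tori of Theorem 1.3, $Z_N(V+W^z)/Z_N(V)$ is holomorphic and has no zeros. Comparison with Gaussian integrals bounds its modulus by $e^{CN^d}$.

By the Borel–Carathéodory inequality, the holomorphic functions $f_N(V+W^z)-f_N(V)$ are therefore locally uniformly bounded. If Proposition 5.1 applies for small real $z$, then Vitali's theorem gives a holomorphic limit on the ball. The choice $W^z=zW$ proves Corollary 1.4.

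For Theorem 1.1(i), Cauchy's estimate bounds $V'''$ on a narrower strip. So the tuples $(V(p_i+\cdot))_i$ satisfy Assumption 1.2 uniformly in $p\in\mathbb R^d$. For small $z\in\mathbb C^d$, the function $V(p_i+z_i+t)-V(p_i+t)$ is the sum of an affine function of $t$ and a remainder with $|W_i^z(t)|\le C|z|t^2$. The affine part adds the holomorphic term $\sum_i(V(p_i+z_i)-V(p_i))$ to $f_N$. Thus $\sigma$ extends to a ball of fixed radius about every real $p$, and these extensions agree on overlaps. ∎

## 6 Examples

**Example 6.1.** Theorem 1.1(i) applies to $V(t)=t^2/2+b\log\cosh t$ for every $b>-1$. It also applies to $V(t)=t^2/2+z\cos t$ for $-1<z<1$, which is the dual form of the lattice dipole gas. By Corollary 1.4, the free energy of that gas is analytic in the activity $z$ throughout this interval of convexity.

**Example 6.2.** Let $\delta\le1$ be as in Theorem 1.3 for $V_i(t)=t^2/2$. Let $\mathcal O$ be the set of real, even, $2\pi$-periodic $C^\infty$ functions with $\|W\|_{C^2}<\delta/8$. With the $C^\infty$ topology it is a Baire space. Write $\sigma_W$ for the surface tension of $t^2/2+W(t)$. The next result implies Theorem 1.1(ii).

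**Proposition 6.3.** *For all $W\in\mathcal O$ outside a meagre set, $\sigma_W$ is nowhere real analytic.*

*Proof.* Let $\varphi$ be Gaussian with covariance $\omega^{-1}$, on a torus as in Theorem 1.3. For real $p$ and complex $W$ with $\|W\|_\infty\le\delta/2$, put
$$\Psi_N(W,p)=N^{-d}\log\mathbb E\exp\Big(-\sum_{x,i}W(p_i+\nabla_i\varphi(x))\Big).$$
As in Section 5, this is holomorphic in $W$ and bounded by $C$. For $W\in\mathcal O$, Proposition 5.1 gives, uniformly in $p$,
$$\Psi_N(W,p)=\tfrac12|p|^2-\sigma_W(p)+\Psi_N(W,0)+O(N^{-1/2}).\tag{6.1}$$

For positive integers $n,\tau$, let $\Psi_{n,\tau}(p)$ be the coefficient of $z^n$ in $\Psi_N(z\cos(\tau\cdot),p)$. It is a trigonometric polynomial in $\tau p_1$ of degree at most $n$, bounded by $C^n$ for real $p$. Its coefficient of $e^{in\tau p_1}$ is
$$\gamma_{n,\tau}=\frac{(-1)^n}{2^nn!}\sum_{x_1=0,\ x_2,\dots,x_n\in\mathbb T}\operatorname{cum}\big(e^{i\tau\nabla_1\varphi(x_1)},\dots,e^{i\tau\nabla_1\varphi(x_n)}\big),\tag{6.2}$$
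where cum is the joint cumulant. Suppose the proposition is false. We derive incompatible bounds on $\gamma_{n,\tau}$.

*Upper bound.* Consider a segment $I$ parallel to $e_1$ with rational endpoints, and a positive integer $K$. Let $\mathcal O_{I,K}$ consist of those $W$ for which the $j$th Chebyshev coefficient of $\sigma_W|_I$ is at most $Ke^{-j/K}$ in modulus, for every $j$. These sets are closed, since $|\sigma_W-\sigma_{W'}|\le2d\|W-W'\|_\infty$. They cover all $W$ for which $\sigma_W$ is analytic somewhere. So one of them contains a $C^r$ neighbourhood of some $W_0$, for some $r\ge2$. Constants may now depend on these choices.

For large $\tau$, let $c_j(w,z)$ be the $j$th Chebyshev coefficient on $I$ of
$$\Psi_N\big(wW_0+z\tau^{-r-1}\cos(\tau\cdot),\ \cdot\ \big).$$
It is holomorphic and bounded by $C$ for $|w|,|z|<3$. Let $j\le\log N$. By (6.1), $|c_j|\le Ce^{-cj}$ for $w$ in a fixed real interval about $1$ and $z\in[-1,1]$. Apply the two-constants theorem in $w$ and then in $z$. This gives $|c_j(0,z)|\le Ce^{-cj}$ for complex $|z|\le1$, with a smaller $c$.

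By Cauchy's estimate, the $j$th Chebyshev coefficient of $\Psi_{n,\tau}|_I$ is at most $C^n\tau^{(r+1)n}e^{-cj}$. Suppose now that $n$ is large, $\tau\le n$ and $\log N\ge n^3$. Then this bound also holds for $j>\log N$. Indeed, $\Psi_{n,\tau}$ has exponential type $n\tau$, so its coefficients are at most $C^ne^{Cn\tau-j}$.

Therefore $|\Psi_{n,\tau}|\le C^n\tau^{(r+1)n}$ when $p_1$ lies in a fixed complex neighbourhood of the segment. For large $\tau$ the segment contains a full period. Shifting the contour in the Fourier integral gives
$$|\gamma_{n,\tau}|\le\exp(Cn\log n-cn\tau).\tag{6.3}$$

*Choice of parameters.* The *energy* of a tuple of sites is $\operatorname{Var}\sum_a\nabla_1\varphi(x_a)$. The energy of a partition of the tuple is the sum of the energies of its parts. Let $\mathcal E(n)$ be the least energy of an $n$-tuple. For $n<N$,
$$\frac1{4d}\le\mathcal E(n)\le C\log(2n).$$
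The upper bound comes from a straight chain. For the lower bound, $\sum_a\nabla_1\varphi(x_a)$ is a nonzero integer combination of heights with total coefficient zero, and $\omega\le4d$.

Take $n_*$ large, and an admissible $N$ with $n_*^3\le\log N\le n_*^4$. Choose $n\le n_*$ minimizing $\mathcal E(n)/\sqrt n$. Then $n\ge cn_*/\log^2n_*$. Set $\tau=\lceil n^{0.9}\rceil$. If $n=n_1+\dots+n_m$ with $m\ge2$, then
$$\sum_i\mathcal E(n_i)\ge\frac{\mathcal E(n)}{\sqrt n}\sum_i\sqrt{n_i}\ge\mathcal E(n)+2g,\qquad g=\frac1{16d\sqrt n}.\tag{6.4}$$

*Lower bound.* Call a tuple *compact* if all its sites lie within $n^3$ of $x_1$. Any other tuple splits into two groups at distance at least $n^2$. The covariance between the groups is at most $Cn^{2-2d}\le g/2$ in modulus. By (6.4), every partition of a non-compact tuple, including the trivial one, has energy at least $\mathcal E(n)+g$. In particular, tuples of least energy are compact.

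For compact tuples, write the cumulant as
$$\sum_{\text{partitions}}(-1)^{m-1}(m-1)!\,e^{-\tau^2\mathcal E/2},$$
where $m$ is the number of parts and $\mathcal E$ is the energy. The trivial partitions give positive terms, whose sum over compact tuples is at least $e^{-\tau^2\mathcal E(n)/2}$. By (6.4), all other terms together have modulus at most $e^{Cn\log n}e^{-\tau^2(\mathcal E(n)+g)/2}$.

For non-compact tuples we use the Battle–Brydges–Federbush tree formula [8]. It states that the cumulant equals
$$\sum_{\mathcal T}\ \prod_{ab\in\mathcal T}\big(-\tau^2\Pi_{11}(x_a,x_b)\big)\int e^{-\tau^2\mathcal E/2}\,\mathrm d\nu_{\mathcal T}(\mathcal E).$$
Here $\mathcal T$ runs over the trees on $\{1,\dots,n\}$, and $\nu_{\mathcal T}$ is a probability measure on the convex hull of the partition energies. The rows of $\Pi$ have $\ell^1$ norm at most $C\log N$. So these tuples contribute at most
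$$n^n(C\tau^2\log N)^ne^{-\tau^2(\mathcal E(n)+g)/2}\le e^{Cn\log n}e^{-\tau^2(\mathcal E(n)+g)/2}.$$

Since $\tau^2g\ge cn^{1.3}$, the positive terms dominate in (6.2). Hence $|\gamma_{n,\tau}|\ge\exp(-Cn^{1.8}\log n)$. But (6.3) gives $|\gamma_{n,\tau}|\le\exp(-cn^{1.9})$. This is a contradiction for large $n_*$. ∎

## 7 Discussion

The works [4, 3] obtain regularity of $\sigma$ from quantitative homogenization. They allow any ratio $\Lambda/\lambda$ and reach the second derivative. The renormalization group [15, 10, 2, 1] gives finer information, but starts near a Gaussian. Here the sensitivity process connects the two regimes, without identifying the homogenized matrix in advance.

The results separate the temperature from the slope. A complex change of temperature is always a perturbation of the kind allowed in Theorem 1.3. A complex change of slope evaluates $V$ off the real axis, and Proposition 6.3 shows that this matters. The effect is absent for $d=1$, where $\sigma$ is the Legendre transform of a logarithmic moment generating function. The straight chains play a role like that of the droplets in Isakov's proof of non-analyticity for the Ising model [16]. The use of Chebyshev coefficients follows Bernstein's argument for separately analytic functions.

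Theorem 1.1 does not characterize the potentials with analytic surface tension. It would be interesting to decide the question for a given non-analytic $V$, and to locate the singular slopes. Our proof also uses the upper bound on $V''$, so it does not cover $V(t)=t^2+t^4$.

## Appendix

**Notation.** $S,M,F$: the splitting of the free field at scale $L$. $G_t,H$: effective energies. $g_x,q_x$: local energy densities. $r_B$: localization errors. $X^+$: neighbourhood of a polymer. $\Gamma_j,\mathcal W_j$: weights at scale $j$. $\mathcal C_j,\mathcal C_j^*$: complex and reference covariances.

*Proof of Proposition 2.1.* We begin with (ii). Let $\vartheta$ be a real even Schwartz function whose Fourier transform is supported in $[-\frac14,\frac14]^d$ and equals $1$ on $[-\frac18,\frac18]^d$. Put
$$\psi^{(l)}(k)=\int\psi(k-y/l)\vartheta(y)\,\mathrm dy.$$
This symbol has range $l/4$. All moments of $\vartheta$ of positive order vanish. The estimate therefore follows from Taylor's formula and the inequality $1+l|k|\le(1+l|k-y/l|)(1+|y|)$.

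For (i), write $A=2(\max A)\sin^2(u/2)$ with $0\le u\le\pi/2$, so that $u\asymp|k|$. With $n_0=\lfloor l/(16d)\rfloor$, put
$$P_l=\Big(\sum_{n=1}^{n_0}n^2\Big)^{-1}\sum_{n=1}^{n_0}\frac{\sin^2(nu/2)}{\sin^2(u/2)} .$$
This is a polynomial in $A$ of degree less than $n_0$. The first estimate follows from $\sum_{n\le n_0}\sin^2(nu/2)\asymp n_0\min(1,n_0^2u^2)$. The second follows from
$$n^2-\frac{\sin^2(nu/2)}{\sin^2(u/2)}=2\sum_{|i|<n}(n-|i|)\sin^2(iu/2)\asymp n^2\min(1,n^2u^2)\qquad(n\ge2).$$
For the third, note that $P_l=P_l^{(l)}$ and move the derivatives onto $\vartheta$. ∎

*Proof of Proposition 5.1.* Let $Z_N^0$ be the partition function with $\varphi=0$ at all sites that have a zero coordinate, and let $f_N^0=-N^{-d}\log Z_N^0$. On the torus of side $mN$, let $y$ be the vector of heights at the nonzero sites that have a coordinate divisible by $N$. Its dimension $n$ is at most $dm^dN^{d-1}$. Its probability density $e^{-\Phi(y)}$ satisfies
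$$e^{-\Phi(0)}=(Z_N^0)^{m^d}/Z_{mN},\qquad\Phi''\le4d\Lambda .$$
The heights have mean zero by translation invariance. The Brascamp–Lieb inequality [7] bounds their variances by those of the Gaussian model with potential $\lambda t^2/2$. So $\mathbb E|y|^2\le Cn\log(mN)$.

Integrating the quadratic upper bound for $\Phi$ about $0$ gives $\Phi(0)\ge-Cn$. Expanding about $y$ instead gives
$$\Phi(0)\le\mathbb E\big[\Phi(y)-y\cdot\Phi'(y)+2d\Lambda|y|^2\big].$$
Here $\mathbb E[y\cdot\Phi'(y)]=n$, and the entropy $\mathbb E\Phi(y)$ is at most $\frac n2\log2\pi+\frac12\mathbb E|y|^2$. Therefore
$$|f_{mN}-f_N^0|\le CN^{-1}\log(mN).$$
For $N\le N'\le N^2$, compare both $f_N^0$ and $f_{N'}^0$ with $f_{NN'}$. This gives $|f_N^0-f_{N'}^0|\le CN^{-1}\log N$. Summing along $N,N^2,N^4,\dots$ shows that $f_N^0$ converges at this rate. The case $m=1$ transfers the result to $f_N$. ∎
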